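\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\colim}{\operatorname*{colim}}

\title{Purity of the Stein weight filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a finite-dimensional Stein space, every cohomology class with finite coefficients, and every finite Galois cover, is pulled back from a smooth projective variety along a holomorphic map. The variety is an Oka manifold, and depends only on the dimension, the degree and the coefficients. We answer two questions of Benoist on the Stein weight filtration: $H^k(S,\Z/m)$ always has weights $\leq k$, and it is pure of weight $k$ when $S$ is a manifold.
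\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Benoist recently proved that the cohomology of a finite-dimensional Stein space $S$ is of algebraic origin. Every class in $H^k(S,\Z/m)$ has the form $f^\ast\gamma$, where $f:S\to V$ is a holomorphic map to a complex algebraic variety and $\gamma\in H^k(V,\Z/m)$; see \cite[Section 6]{Benoist}. The cohomology of algebraic varieties carries a weight filtration even with finite coefficients \cite{GilletSoule,GuillenNavarro}. One thus obtains an exhaustive filtration
\[
W_i^{\mathrm{St}}H^k(S,\Z/m)=\bigcup_{f:S\to V} f^\ast W_iH^k(V,\Z/m),
\]
the \emph{Stein weight filtration}. Two basic questions about it are left open in \cite[Section 6.3]{Benoist}.
\begin{enumerate}
\item[{\rm (1)}] Is $W_k^{\mathrm{St}}H^k(S,\Z/m)$ always all of $H^k(S,\Z/m)$?
\item[{\rm (2)}] If $S$ is a manifold, is $W_{k-1}^{\mathrm{St}}H^k(S,\Z/m)$ always zero?
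\end{enumerate}

For affine varieties, the analogue of (1) is false: The generator of $H^1(\C^\times,\Z/m)$ has weight $2$. However, this class is pulled back from an elliptic curve along the holomorphic map $\C^\times\to\C^\times/q^{\Z}$. Our main result is that such a map exists for every class.

\begin{theorem}\label{thm:main}
Let $n,k\geq 1$ and let $A$ be a finite abelian group. There is a connected smooth projective variety $X$ that is an Oka manifold, and a class $\beta\in H^k(X,A)$, with the following property. For every Stein space $S$ of dimension $\leq n$ and every $\alpha\in H^k(S,A)$, there is a holomorphic map $f:S\to X$ with $f^\ast\beta=\alpha$.
\end{theorem}

In degree $1$, the group need not be abelian.

\begin{theorem}\label{thm:torsors}
Let $n\geq 1$ and let $G$ be a finite group. There is a $G$-torsor $\tilde X\to X$ over a connected smooth projective Oka variety such that every $G$-torsor over a Stein space $S$ of dimension $\leq n$ is its pullback along some holomorphic map $S\to X$.
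\end{theorem}

Both of Benoist's questions have a positive answer.

\begin{theorem}\label{thm:weights}
Let $S$ be a finite-dimensional Stein space, and let $k\geq 0$ and $m\geq 1$.
\begin{enumerate}
\item[{\rm (i)}] One has $W_k^{\mathrm{St}}H^k(S,\Z/m)=H^k(S,\Z/m)$.
\item[{\rm (ii)}] If $S$ is a manifold, then $W_{k-1}^{\mathrm{St}}H^k(S,\Z/m)=0$.
\end{enumerate}
\end{theorem}

Part (i) follows from Theorem~\ref{thm:main}. Part (ii) is much easier, and is independent of the rest of the paper.

We indicate how these statements relate to earlier work. In \cite{Benoist}, the variety $V$ comes from a comparison with the \'etale cohomology of $\mathcal O(S)$, and is affine. The Oka manifolds used there are complements of compact sets in $\C^N$, modelling Moore spaces. On the projective side, the Godeaux--Serre varieties \cite{SerreMexico} approximate $BG$ in any range of degrees. They are quotients of complete intersections of large degree, and no Oka principle is available for them. Closest to Theorem~\ref{thm:torsors} is a result of Guo--Kusakabe--Wang \cite{GKW}, who construct projective Oka manifolds with any given finite fundamental group by resolving finite quotients of powers of an elliptic curve. Theorem~\ref{thm:torsors} requires more than control of $\pi_1$: The map $X\to BG$ must have a section over the $n$-skeleton. The recent analytic input that we use is the extension theorem of An--Du--Guo--Wang--Xie \cite{ADGWX}, recalled as Theorem~\ref{thm:extension}.

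The proof has three steps. By the Oka principle, one has to map a finite skeleton $T$ of $K(A,k)$ continuously to a projective Oka manifold, so that the tautological class is a pullback. The first step shows that a \emph{stable} map from $T$ to a projective Oka manifold $Y$ is enough. By the Barratt--Priddy--Quillen theorem, a stable map gives an actual map to the plus construction of a configuration space of points with labels in $Y$. Once two points are allowed to collide, as in the Hilbert scheme, the perfect subgroup killed by the plus construction dies. The plus construction therefore maps to a resolved symmetric power, which is again Oka.

Stable maps can be subtracted. In the second step, we use the difference of two torsion sections of an abelian scheme to kill the attaching maps of a lens space, one at a time. This proves Theorem~\ref{thm:torsors}. The third step reduces higher degrees to finite groups. We prove a version of the Kan--Thurston theorem \cite{KanThurston} in which $K(\Z/p^a,k)$ is approximated in mod $p$ homology by classifying spaces of finite groups.

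\begin{remark}
Taking Bocksteins, Theorem~\ref{thm:main} also shows that every torsion class in $H^\ast(S,\Z)$ comes from a smooth projective variety. We make no claim about integral classes of infinite order.
\end{remark}

\section{Oka manifolds}

A complex manifold $X$ is Oka if every holomorphic map to $X$ from a neighborhood of a compact convex set $K\subset\C^N$ is, on $K$, a uniform limit of holomorphic maps $\C^N\to X$. We use the following standard facts, going back to Gromov \cite{Gromov}; see \cite[Sections 5.4 and 5.6]{Forstneric}.

\begin{theorem}\label{thm:oka}\leavevmode
\begin{enumerate}
\item[{\rm (i)}] Complex tori are Oka, as are complements in $\C^N$ of algebraic subsets of codimension $\geq 2$. Finite products of Oka manifolds are Oka.
\item[{\rm (ii)}] If $X'\to X$ is an unramified holomorphic covering of connected manifolds, then $X'$ is Oka if and only if $X$ is.
\item[{\rm (iii)}] Every continuous map from a Stein space to an Oka manifold is homotopic to a holomorphic map.
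\end{enumerate}
\end{theorem}

For nonreduced Stein spaces, (iii) is contained in \cite[Theorem 2.1]{Benoist}. We also need the analytic extension theorem \cite[Theorem 1.9]{ADGWX}; see \cite[Section 7]{ADGWX2} for other applications to projective varieties.

\begin{theorem}[An--Du--Guo--Wang--Xie]\label{thm:extension}
Let $X$ be a connected complex manifold and let $Z\subsetneq X$ be a closed analytic subset. If $X\setminus Z$ is Oka, then $X$ is Oka.
\end{theorem}

From now on, a \emph{projective Oka manifold} is a connected smooth complex projective variety that is Oka. A \emph{stable map} $u$ from a space $T$ to a space $Y$ is a map of spectra $\Sigma^\infty T_+\to\Sigma^\infty Y_+$. Homotopy classes of stable maps form an abelian group, and the pullback $u^\ast$ on cohomology is additive in $u$. Fibres, pushouts and colimits of spaces are taken in the homotopical sense.

\begin{definition}
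Let $T$ be a connected finite CW complex, $A$ a finite abelian group, and $k\geq 1$. A class $\alpha\in H^k(T,A)$ is realizable if $\alpha=f^\ast\beta$ for a continuous map $f:T\to Y$ to a projective Oka manifold and a class $\beta\in H^k(Y,A)$. It is stably realizable if the same holds with a stable map $f$.
\end{definition}

We fix CW models of the spaces $K(A,k)$ with finite skeleta, and write $\iota$ for the tautological class and its restrictions. Suppose that $\iota$ is realized on the $n$-skeleton by a pair $(Y,\beta)$. By cellular approximation, every class in $H^k(T,A)$, on any CW complex $T$ of dimension $\leq n$, is then a pullback of $\beta$. We call such a pair \emph{$n$-universal}. The same terminology applies to torsors under a finite group.

\section{Symmetric powers}

In this section we pass from stable maps to continuous maps.

\begin{theorem}\label{thm:destabilize}
Every stably realizable class is realizable.
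\end{theorem}

We first recall the topological input. Let $(Y,y)$ be a connected pointed CW complex with fundamental group $\pi$, and put
\[
B_N=(E\Sigma_N\times Y^N)/\Sigma_N,\qquad \pi_1(B_N)=\pi^N\rtimes\Sigma_N.
\]
For $N\geq 5$, let $P_N\subset\pi_1(B_N)$ be the normal closure of the alternating group. It is perfect, being generated by perfect subgroups. Modulo $P_N$, the $N$ commuting copies of $\pi$ are identified, so the quotient is $\pi^{\mathrm{ab}}\times\Z/2$. Thus $P_N$ is the commutator subgroup. Let $B_N\to B_N^+$ be the plus construction with respect to $P_N$. This map is an isomorphism on cohomology, and any map out of $B_N$ that kills $P_N$ extends to $B_N^+$.

The space $\bigsqcup_{N\geq 0}B_N$ is the free $E_\infty$-monoid on $Y$. Adding the point $y$ defines maps $B_N\to B_{N+1}$. Write $Q=\Omega^\infty\Sigma^\infty Y_+$, and let $Q_0$ be its identity component.

\begin{theorem}[Barratt--Priddy, Quillen, Segal]\label{thm:bpq}
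The group completion of $\bigsqcup_N B_N$ is $Q$. The maps $B_N\to Q$, translated by $-N[y]$, induce an equivalence
\[
\colim_N B_N^+\simeq Q_0.
\]
\end{theorem}

See \cite{BarrattPriddy,Segal}, and \cite{McDuffSegal,RandalWilliams} for the formulation with the plus construction. The geometric input is the following.

\begin{lemma}\label{lem:hilbert}
Let $Y$ be a projective Oka manifold, and let $N\geq 5$ and $c\geq 2$. Let $\mathrm{Conf}_N(\C^c)$ be the space of ordered $N$-tuples of distinct points of $\C^c$, and put
\[
U=(\mathrm{Conf}_N(\C^c)\times Y^N)/\Sigma_N.
\]
There is an open immersion of $U$ into a projective Oka manifold $X$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] The projection $U\to\Sym^N(Y)$ extends to $X$.
\item[{\rm (ii)}] The map $\pi_1(U)=\pi^N\rtimes\Sigma_N\to\pi_1(X)$ kills $P_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\mathrm{Conf}_N(\C^c)$ is the complement in $\C^{cN}$ of finitely many linear subspaces of codimension $c$. It is therefore $(2c-2)$-connected, which gives the description of $\pi_1(U)$. Moreover $U$ is Oka, by Theorem~\ref{thm:oka}~(i) and (ii).

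In the Hilbert scheme of $N$ points on $\mathbb P^c\times Y$, let $H$ be the open set of subschemes whose support has at least $N-1$ points. It is smooth and irreducible, and contains $U$ as a dense open subset. Let $X$ be a projective resolution of the closure of $H$ that is an isomorphism over $H$. As $X\setminus U$ is a proper closed algebraic subset, $X$ is Oka by Theorem~\ref{thm:extension}. The Hilbert--Chow morphism gives (i).

For (ii), choose distinct points $w_3,\ldots,w_N\in\C^c$ outside the closed unit ball. For $|t|\leq 1$, consider the subscheme
\[
\big(\{z_1^2=t,\ z_2=\ldots=z_c=0\}\sqcup\{w_3,\ldots,w_N\}\big)\times\{y\}.
\]
This defines a map from the closed disc to $H\subset X$. Its boundary lies in $U$ and represents a transposition in $\Sigma_N\subset\pi_1(U)$. The kernel of $\pi_1(U)\to\pi_1(X)$ thus contains the normal closure of $\Sigma_N$, and in particular $P_N$.
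\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:destabilize}]
Let $\alpha=u^\ast\beta$, where $u$ is a stable map from $T$ to a projective Oka manifold $Y$ and $\beta\in H^k(Y,A)$. Choose a topological abelian group $K$ modelling $K(A,k)$, and a map $b:Y\to K$ representing $\beta$, with $b(y)=0$. The sum
\[
\Sym^N(Y)\to K:\ (y_1,\ldots,y_N)\mapsto b(y_1)+\ldots+b(y_N)
\]
defines a class $\beta_N\in H^k(\Sym^N(Y),A)$. The composites $B_N\to\Sym^N(Y)\to K$ form the map of $E_\infty$-monoids that extends $b$. Its group completion is the infinite loop map $\tilde b:Q\to K$ determined by $\beta$.

Regard $u$ as a map $T\to Q$. By adjunction, $\tilde b\circ u$ represents $\alpha$. Since $T$ is connected, we can translate $u$ by a multiple of $[y]$ so that it lands in $Q_0$. This does not change the class of $\tilde b\circ u$. By Theorem~\ref{thm:bpq} and compactness, $u$ factors through $B_N^+$ for some $N\geq 5$. Thus $\alpha$ is the pullback of the unique class $\beta_N^+\in H^k(B_N^+,A)$ that agrees on $B_N$ with the pullback of $\beta_N$.

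Choose $c\geq 2$ with $2c-1>\dim T$, and let $U\subset X$ be as in Lemma~\ref{lem:hilbert}. An equivariant map $\mathrm{Conf}_N(\C^c)\to E\Sigma_N$ induces a $(2c-1)$-connected map $U\to B_N$ over $\Sym^N(Y)$. The induced map $U^+\to B_N^+$ is its pushout along $U\to U^+$, so it is also $(2c-1)$-connected. Hence $u$ lifts to a map $T\to U^+$.

By Lemma~\ref{lem:hilbert}~(ii), the inclusion $U\subset X$ extends to $U^+\to X$. Let $\beta_X\in H^k(X,A)$ be the pullback of $\beta_N$. The pullbacks of $\beta_X$ and $\beta_N^+$ to $U^+$ agree, because they agree on $U$. Therefore the composite $T\to U^+\to X$ pulls $\beta_X$ back to $\alpha$.
\end{proof}

\section{Finite covers}

We start with cyclic groups. Fix $m\geq 2$, and identify classes in $H^1(-,\Z/m)$ with $\Z/m$-torsors.

\begin{lemma}\label{lem:sections}
Let $X$ be a projective Oka manifold, and let $q:\tilde X\to X$ be a $\Z/m$-torsor with class $\beta$. There are a projective Oka manifold $Y$, a class $\gamma\in H^1(Y,\Z/m)$, and maps $s_0,s_1:X\to Y$ such that
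\[
s_0^\ast\gamma=0,\qquad s_1^\ast\gamma=\beta,
\]
and such that $s_0\circ q$ and $s_1\circ q$ are homotopic.
\end{lemma}

\begin{proof}
Write the group $\Z/m$ multiplicatively as $C=\langle g\rangle$. Let $\Lambda\subset\Z[C]$ be the augmentation ideal, and put $\Lambda_\C=\Lambda\otimes\C$. Then $C$ acts on the abelian variety
\[
J=\Lambda_\C/(\Lambda\oplus i\Lambda)\cong(\C/\Z[i])^{m-1}.
\]
Put $Y=(J\times\tilde X)/C$. This is smooth and projective, and connected because it is a $J$-bundle over $X$. It is Oka by Theorem~\ref{thm:oka}~(i) and (ii).

Consider the vector
\[
v=\frac1m\sum_{j=0}^{m-1}g^j-1\in\Lambda_\C.
\]
It satisfies $v-gv=g-1\in\Lambda$, so its image $\bar v\in J$ is fixed by $C$. Let $s_0$ and $s_1$ be the sections of $Y\to X$ given by the fixed points $0$ and $\bar v$. Then $s_0q(x)=[0,x]$ and $s_1q(x)=[\bar v,x]$. A path from $0$ to $\bar v$ in $J$ gives the required homotopy.

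The map $\Lambda_\C\times\tilde X\to Y$ is a torsor under the group $\Pi=(\Lambda\oplus i\Lambda)\rtimes C$, which acts affinely on the first factor and through $C$ on the second. The homomorphism
\[
\Lambda\to\Z/m:\ \sum_j n_jg^j\mapsto\sum_j jn_j
\]
is $C$-invariant, since $\sum_j n_j=0$. It therefore extends to a homomorphism $\varphi:\Pi\to\Z/m$ that vanishes on $i\Lambda$ and on $C$. Let $\gamma$ be the class of the $\Z/m$-torsor induced along $\varphi$.

After pullback along $s_0$, the $\Pi$-torsor has the reduction $\{0\}\times\tilde X$ to the subgroup $C$. Hence $s_0^\ast\gamma=0$. After pullback along $s_1$, it has the reduction $\{v\}\times\tilde X$ to the stabilizer of $v$. This stabilizer is generated by $(g-1,g)\in\Pi$, which acts on $\tilde X$ as $g$ and has $\varphi(g-1,g)=1$. Hence $s_1^\ast\gamma=\beta$.
\end{proof}

\begin{proposition}\label{prop:cyclic}
For every $n\geq 1$, there is an $n$-universal $\Z/m$-torsor over a projective Oka manifold.
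\end{proposition}

\begin{proof}
Let $T^n$ be the $n$-skeleton of the infinite lens space $K(\Z/m,1)$, with one cell in each dimension. We show by induction that $\iota\in H^1(T^n,\Z/m)$ is realizable. For $T^1=S^1$, use the inclusion $\mathbb R/\Z\subset\C/\Z[i]$.

Assume that $f:T^n\to X$ satisfies $f^\ast\beta=\iota$, and apply Lemma~\ref{lem:sections} to $\beta$. The stable map
\[
u=s_1f-s_0f:\ \Sigma^\infty T^n_+\to\Sigma^\infty Y_+
\]
satisfies $u^\ast\gamma=\iota$. Let $a:S^n\to T^n$ be the attaching map of the next cell. As $\iota$ extends to $T^{n+1}$, we have $(fa)^\ast\beta=0$, so $fa$ lifts to $\tilde X$. It follows that $s_1fa$ and $s_0fa$ are homotopic. In other words, $u$ is null-homotopic on $\Sigma^\infty S^n_+$.

We can thus glue $u$ with the zero map on $\Sigma^\infty D^{n+1}_+$, and get a stable map from $T^{n+1}$ to $Y$. It pulls $\gamma$ back to $\iota$, because restriction to $T^n$ is injective on $H^1$. Theorem~\ref{thm:destabilize} completes the induction.
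\end{proof}

General groups follow by coinduction.

\begin{corollary}\label{cor:groups}
For every finite group $G$ and every $n\geq 1$, there is an $n$-universal $G$-torsor over a projective Oka manifold.
\end{corollary}

\begin{proof}
For each subgroup $H\subset G$ of prime order, let $Z_H$ be the total space of an $n$-universal $H$-torsor as in Proposition~\ref{prop:cyclic}. The torsor is nontrivial, so $Z_H$ is connected. It is thus a projective Oka manifold with a free action of $H$. Let
\[
\mathrm{Map}_H(G,Z_H)=\{\phi:G\to Z_H\mid \phi(hx)=h\phi(x)\ \text{for all } h\in H,\ x\in G\},
\]
with the $G$-action $(g\phi)(x)=\phi(xg)$. As a variety, this is a power of $Z_H$. It has no $H$-fixed point, since $(h\phi)(1)=h\phi(1)$. Therefore $G$ acts freely on
\[
\tilde X=\prod_H\mathrm{Map}_H(G,Z_H),
\]
and $X=\tilde X/G$ is a projective Oka manifold.

Let $\tilde T\to T$ be a $G$-torsor over a CW complex of dimension $\leq n$. Each $\tilde T/H$ is again such a complex, so there are $H$-equivariant maps $\psi_H:\tilde T\to Z_H$. Sending $t$ to the functions $x\mapsto\psi_H(xt)$ gives a $G$-equivariant map $\tilde T\to\tilde X$. This identifies $\tilde T$ with the pullback of $\tilde X$ along the induced map $T\to X$.
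\end{proof}

\section{Eilenberg--MacLane spaces}

Call a space \emph{$\pi$-finite} if it is connected, its homotopy groups are finite, and almost all of them vanish. Fix a prime $p$. The next theorem is modelled on \cite{KanThurston}, where amalgams with acyclic groups play the role of cones. We combine this idea with Ganea's fibre--cofibre construction \cite{Ganea}, and return to a finite group after each amalgam.

\begin{theorem}\label{thm:kanthurston}
Let $K$ be a $\pi$-finite space. There is a sequence
\[
BG_0\to BG_1\to BG_2\to\ldots
\]
of spaces over $K$, with all $G_j$ finite groups, such that the fibre of $\colim_j BG_j\to K$ has the $\F_p$-homology of a point.
\end{theorem}

Our substitutes for acyclic groups come from Quillen's vanishing theorem \cite[Theorem 6]{Quillen}: For all $s,d\geq 1$,
\begin{equation}\label{eq:quillen}
H^i(\mathrm{GL}_s(\F_{p^d}),\F_p)=0\qquad\text{for }0<i<d(p-1).
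\end{equation}
The return to finite groups uses the following standard lemma.

\begin{lemma}\label{lem:good}
Let $\Gamma$ be a finitely generated virtually free group and $K$ a $\pi$-finite space. Any map $B\Gamma\to K$ factors up to homotopy through $BG$, for some finite quotient $G$ of $\Gamma$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is good in the sense of Serre \cite[Chapter I, \S 2.6]{SerreGalois}. This means that for every finite $\Gamma$-module $M$ and every $i$,
\[
\colim_G H^i(G,M)\cong H^i(\Gamma,M),
\]
where $G$ runs over the finite quotients through which the action factors. We go up the Postnikov tower of $K$. The claim is clear for $\tau_{\leq 1}K$. Suppose that a factorization through $BG\to\tau_{\leq j}K$ is given, and put $M=\pi_{j+1}(K)$. The obstruction to lifting this map to $\tau_{\leq j+1}K$ lies in $H^{j+2}(G,M)$. It vanishes on $\Gamma$, hence after passing to a larger quotient $G$. Choose a lift. Over $B\Gamma$, it differs from the given lift by a class in $H^{j+1}(\Gamma,M)$. After enlarging $G$ once more, this class comes from $G$, and we can correct our lift by it.
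\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kanthurston}]
Homology has $\F_p$-coefficients in this proof. For a space $D$ over $K$, write $\fib(D)$ for its fibre over a fixed base point. The functor $\fib$ commutes with colimits.

We use induction on the smallest $h\geq 1$ such that $\pi_i(K)=0$ for $i>h$. For $h=1$, take the constant sequence. Let $h\geq 2$. Applying Lemma~\ref{lem:good} to a finite wedge of circles, we find a map $BG_0\to K$ that is surjective on $\pi_1$. It then suffices to prove the following claim, and to apply it repeatedly with $r=1,2,\ldots$.

\smallskip
\emph{Let $G$ be finite, let $BG\to K$ be surjective on $\pi_1$, and let $r\geq 1$. There are a finite group $G'$ and a map $BG\to BG'$ over $K$ such that $\fib(BG)\to\fib(BG')$ is zero on $\tilde H_i$ for $i\leq r$.}
\smallskip

Put $F=\fib(BG)$. By the long exact sequence, $F$ is $\pi$-finite and $\pi_i(F)=0$ for $i>h-1$. By induction, there are finite groups $N_j$ and a map $B=\colim_j BN_j\to F$ with acyclic fibre. In particular, this map is an isomorphism on homology.

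For any space $Z$ over $F$, let $D(Z)$ be the pushout of
\[
BG\leftarrow Z\to\ast.
\]
As $F=BG\times_K\ast$, this is a diagram over $K$. Thus $\fib(D(Z))$ is the pushout of
\begin{equation}\label{eq:ganea}
F\leftarrow Z\times\Omega K\to\Omega K.
\end{equation}
For $Z=F$, the two arrows identify the middle term with the product of the outer terms. So $\fib(D(F))$ is the join of $F$ and $\Omega K$, and the inclusion of $F$ into it is null-homotopic. By Mayer--Vietoris, $\fib(D(B))\to\fib(D(F))$ is an isomorphism on homology. Hence
\[
F\to\fib(D(B))=\colim_j\fib(D(BN_j))
\]
is zero on reduced homology. The groups $H_i(F)$ are finite. We can therefore choose $N=N_j$ such that $F\to\fib(D(BN))$ is zero on $\tilde H_i$ for all $i\leq r$.

Next, we replace $D(BN)$ by a graph of finite groups. The map $BN\to BG$ is induced by a homomorphism $\rho:N\to G$. By \eqref{eq:quillen} and the regular representation, there is an embedding $e:N\to L$ into a finite group with $\tilde H_i(BL)=0$ for $i\leq r+1$. Let $D'$ be the pushout of
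\[
BG\times BL\xleftarrow{(\rho,e)}BN\xrightarrow{e}BL.
\]
Both homomorphisms are injective, so $D'=B\Gamma$ for the virtually free group $\Gamma=(G\times L)\ast_N L$. Collapsing $BL$ gives a map $D'\to D(BN)$, through which we view $D'$ as a space over $K$. Then $\fib(D')$ is the pushout of
\[
F\times BL\leftarrow BN\times\Omega K\to\Omega K\times BL.
\]
Comparing this with \eqref{eq:ganea} by Mayer--Vietoris, we see that $\fib(D')\to\fib(D(BN))$ is an isomorphism on $H_i$ for $i\leq r$.

The inclusion $BG\times\{\ast\}\to D'$ lifts $BG\to D(BN)$. It follows that $F\to\fib(D')$ is zero on $\tilde H_i$ for $i\leq r$. Finally, by Lemma~\ref{lem:good}, the map $D'\to K$ factors through $BG'$ for a finite quotient $G'$ of $\Gamma$. The composite $BG\to D'\to BG'$ proves the claim.
\end{proof}

\begin{corollary}\label{cor:universal}
For all $n,k\geq 1$ and every finite abelian group $A$, there is a projective Oka manifold $X$ with an $n$-universal class $\beta\in H^k(X,A)$.
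\end{corollary}

\begin{proof}
Taking products, we can assume that $A=\Z/p^a$. Let $T$ be the $n$-skeleton of $K=K(A,k)$. By Theorem~\ref{thm:destabilize}, it suffices to see that $\iota\in H^k(T,A)$ is stably realizable.

Let $B=\colim_j BG_j\to K$ be as in Theorem~\ref{thm:kanthurston}. This map is an isomorphism on $\F_p$-homology. It is also an isomorphism on rational homology, as both sides are rationally acyclic. Let $R$ be the cofibre of $\Sigma^\infty B_+\to\Sigma^\infty K_+$. Then $R$ is connective, and its integral homology groups are torsion without $p$-torsion. By the Hurewicz theorem modulo this Serre class, the same holds for its homotopy groups. As $T$ is a finite complex, every map $\Sigma^\infty T_+\to R$ thus has finite order prime to $p$.

It follows that for some integer $\ell\equiv 1\bmod p^a$, the $\ell$-th multiple of the inclusion $T\subset K$ lifts to a stable map $u$ from $T$ to $B$. By compactness, $u$ factors through the $n'$-skeleton $T'$ of $BG$, for some $G=G_j$ and some $n'\geq 1$. If $\gamma\in H^k(BG,A)$ denotes the pullback of $\iota$, then $u^\ast\gamma=\ell\iota=\iota$.

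By Corollary~\ref{cor:groups}, the inclusion $T'\subset BG$ factors up to homotopy through a projective Oka manifold $Y$. The pullback of $\gamma$ to $Y$, together with the composite stable map from $T$ to $Y$, gives a stable realization of $\iota$.
\end{proof}

\section{Stein spaces}

It remains to deduce the theorems of the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:torsors}]
Take the $n$-universal class of Corollary~\ref{cor:universal}, respectively the $n$-universal torsor of Corollary~\ref{cor:groups}. By Hamm's theorem \cite{Hamm}, a Stein space $S$ of dimension $\leq n$ has the homotopy type of a CW complex of dimension $\leq n$. The given class or torsor on $S$ is therefore a pullback along a continuous map $S\to X$. By Theorem~\ref{thm:oka}~(iii), this map is homotopic to a holomorphic one.
\end{proof}

For Theorem~\ref{thm:weights}, we need only three standard properties of the weight filtration on the cohomology $H^k(V,\Z/m)$ of algebraic varieties.
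\begin{enumerate}
\item[{\rm (a)}] It is preserved by pullback along algebraic morphisms.
\item[{\rm (b)}] If $V$ is smooth and projective, then $W_kH^k(V,\Z/m)=H^k(V,\Z/m)$.
\item[{\rm (c)}] If $V$ is smooth, then $W_{k-1}H^k(V,\Z/m)=0$.
\end{enumerate}
It makes no difference whether one allows all varieties or only affine ones in the definition of $W^{\mathrm{St}}$: The proof below uses an affine variety in (i), and allows any variety in (ii).

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
For (i), a class of degree $0$ is pulled back from a finite set of points, so assume $k\geq 1$. By Theorem~\ref{thm:main}, any $\alpha\in H^k(S,\Z/m)$ is of the form $f^\ast\beta$, for a holomorphic map $f:S\to X$ to a smooth projective variety. By Jouanolou's device, there is a torsor $V\to X$ under a vector bundle whose total space is affine. Its pullback to $S$ has a holomorphic section by Cartan's Theorem B, so $f$ lifts to $V$. The pullback of $\beta$ to $V$ lies in $W_k$ by (a) and (b). Hence $\alpha\in W_k^{\mathrm{St}}$.

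For (ii), let $\alpha=f^\ast\gamma$ with $f:S\to V$ holomorphic and $\gamma\in W_{k-1}H^k(V,\Z/m)$. We may assume that $S$ is connected. By (a), we may replace $V$ by the reduced Zariski closure of $f(S)$, which is irreducible by the identity theorem. Choose a resolution $\rho:V'\to V$ that is an isomorphism over a dense Zariski open subset $V_0$. By (a) and (c), we have $\rho^\ast\gamma=0$.

The open set $S_0=f^{-1}(V_0)$ is the complement of a proper closed analytic subset of $S$. Let $S'$ be the closure of $S_0$ in $S\times_V V'$, with its reduced structure. This is an irreducible complex space, and $q:S'\to S$ is proper and an isomorphism over $S_0$. In particular, $q_\ast[S']=[S]$ in Borel--Moore homology. As $f\circ q$ factors through $V'$, we have $q^\ast\alpha=0$. The projection formula gives
\[
\alpha\cap[S]=q_\ast(q^\ast\alpha\cap[S'])=0.
\]
Since $S$ is a manifold, Poincar\'e duality shows that $\alpha=0$.
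\end{proof}

\begin{thebibliography}{99}

\bibitem{ADGWX} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang and S.-Y.~Xie, \emph{Local characterizations of Oka manifolds}, arXiv:2610.10475.

\bibitem{ADGWX2} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang and S.-Y.~Xie, \emph{Oka manifolds are ubiquitous}, arXiv:2610.10493.

\bibitem{BarrattPriddy} M.~Barratt and S.~Priddy, \emph{On the homology of non-connected monoids and their associated groups}, Comment. Math. Helv. \textbf{47} (1972), 1--14.

\bibitem{Benoist} O.~Benoist, \emph{\'Etale cohomology of Stein algebras}, arXiv:2604.05625.

\bibitem{Forstneric} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, second edition, Ergeb. Math. Grenzgeb. (3) \textbf{56}, Springer, 2017.

\bibitem{Ganea} T.~Ganea, \emph{A generalization of the homology and homotopy suspension}, Comment. Math. Helv. \textbf{39} (1965), 295--322.

\bibitem{GilletSoule} H.~Gillet and C.~Soul\'e, \emph{Descent, motives and $K$-theory}, J. Reine Angew. Math. \textbf{478} (1996), 127--176.

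\bibitem{Gromov} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989), 851--897.

\bibitem{GuillenNavarro} F.~Guill\'en and V.~Navarro Aznar, \emph{Un crit\`ere d'extension des foncteurs d\'efinis sur les sch\'emas lisses}, Publ. Math. IH\'ES \textbf{95} (2002), 1--91.

\bibitem{GKW} B.~Guo, Y.~Kusakabe and P.-C.~Wang, \emph{Oka realizations, fundamental groups, and holomorphic cofibrations}, arXiv:2610.17044.

\bibitem{Hamm} H.~A.~Hamm, \emph{Zum Homotopietyp Steinscher R\"aume}, J. Reine Angew. Math. \textbf{338} (1983), 121--135.

\bibitem{KanThurston} D.~M.~Kan and W.~P.~Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{McDuffSegal} D.~McDuff and G.~Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. \textbf{31} (1976), 279--284.

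\bibitem{Quillen} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972), 552--586.

\bibitem{RandalWilliams} O.~Randal-Williams, \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. \textbf{64} (2013), 795--803.

\bibitem{Segal} G.~Segal, \emph{Categories and cohomology theories}, Topology \textbf{13} (1974), 293--312.

\bibitem{SerreMexico} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

\bibitem{SerreGalois} J.-P.~Serre, \emph{Cohomologie galoisienne}, fifth edition, Lecture Notes in Math. \textbf{5}, Springer, 1994.

\end{thebibliography}

\end{document}
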